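\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Finf}{\mathrm{F}_{\infty}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\lb}{{\lhd}}
\newcommand{\rb}{{\rhd}}

\begin{document}

\title{Convergent presentations and the converse of Squier's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the existence of finite convergent presentations. A monoid that has one has a decidable word problem, a regular set of normal forms and, by Squier's theorem and its refinements, resolutions that are finite in every dimension. We prove that these conditions are not sufficient, even for groups. We exhibit a torsion-free group of type~$\Finf$, with a polynomial-time word problem and regular normal forms, that has no finite convergent presentation over any set of generators. The obstruction is the rate of growth of its Betti numbers. For monoids, we show that a finite aspherical presentation and a polynomial-time word problem are not sufficient either.
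\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Convergent presentations as programs}
A finite convergent presentation of a monoid solves its word problem by the simplest means: one applies finitely many oriented relations, anywhere and in any order, until a normal form is reached. For example, the rule $ba\to ab$ sorts the words in $a$ and $b$, and so decides equality in~$\Nb^2$. Matthias Jantzen asked whether every finitely presented monoid with a decidable word problem has a presentation of this kind, the choice of generators being free; see \cite[Section~5.3]{Polygraphs} for the history.

Craig Squier gave a negative answer by finding a homological obstruction: a monoid with a finite convergent presentation is of type~$\FP_3$ \cite{Squier87}. David Anick, John Groves and Yuji Kobayashi obtained type~$\FP_\infty$ \cite{Anick86,Groves90,Kobayashi90}. For groups, Kenneth Brown's version gives type~$\Finf$, that is, a classifying space with finitely many cells in each dimension~\cite{Brown92}. Squier, Friedrich Otto and Kobayashi added the homotopical condition of finite derivation type~\cite{SOK94}, which Yves Guiraud and Philippe Malbos extended to all dimensions with polygraphic resolutions~\cite{GM12}. An obstruction of another nature is that the normal forms constitute a regular language. It was used by Kobayashi for monoids \cite{Kobayashi95,OKK98} and by Corentin Bodart for groups~\cite{Bodart22}.

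Guillaume Bonfante and Guiraud have shown that a class of convergent polygraphic programs computes exactly the polynomial-time functions~\cite{BG09}. They ended their study by proposing to look for obstructions to convergence in the style of Squier, and to draw negative results from homological algebra. We follow this proposal in Squier's original setting, and we consider the converse of his theorem. Suppose that a group has an easy word problem and satisfies all the conditions above. Must it have a finite convergent presentation?

Many classes of groups have been shown to have one; see the recent work of Robert Gray and Marco Linton~\cite{GL26}. Characterizing the monoids that do is Problem~23 in Assaf Kfoury's survey~\cite{Kfoury26}. To our knowledge, no group of type~$\Finf$ with a decidable word problem was known to have none. We give such a group.

\subsection*{Counting the cells of a resolution}
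Squier's conditions say that some resolution has finitely many cells in each dimension. We use the number of these cells. Those produced by a convergent presentation are chains of overlapping rules, and a chain can be extended in boundedly many ways. Hence the Betti numbers of the monoid grow at most exponentially. Type~$\Finf$ imposes no such limit.

Our running example is built from Richard Thompson's group~$F$, which acts on the set~$D$ of dyadic rationals in $(0,1)$. One puts an integer-valued lamp at each point of $D\times D$, and one lets $F\times F$ move the lamps:
$$
G \:=\: \Zb\wr_{D\times D}(F\times F).
$$
Up to this action, a finite set of lamps is described by the relative order of its abscissas and of its ordinates. There are finitely many such patterns of each size, and this is why $G$ is of type~$\Finf$. But every permutation of $n$ letters is a pattern, and each pattern gives a cohomology class. So the $n$-th Betti number of~$G$ is at least~$n!$, which no finite convergent presentation can accommodate (Theorem~\ref{T:group}). The group~$G$ has regular normal forms, so that the older obstruction does not detect it.

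The ingredients have separate origins. The exponential bound is implicit in the resolutions of Anick and Kobayashi. Finiteness properties of permutational wreath products are due to Yves de Cornulier~\cite{Cornulier06}, to Laurent Bartholdi, de Cornulier and Dessislava Kochloukova~\cite{BCK15}, and to Peter Kropholler and Armando Martino~\cite{KM16}; Proposition~\ref{P:finite} is a special case of their results, which we prove for completeness. The factorial count for two independent orders is classical in the theory of oligomorphic groups~\cite{Cameron90}. What is new is the use of the growth of cohomology as an obstruction, on a group chosen to pass the other tests.

One might hope to restore the converse by adding the exponential bound to Squier's conditions. For monoids, we show that no bound on the number of cells can do so: we give a finite aspherical presentation, with a polynomial-time word problem, of a monoid that has no finite convergent presentation (Theorem~\ref{T:monoid}). There, the obstruction is Kobayashi's. We do not obtain a finite-dimensional counterexample among groups.

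The first part of this document derives the growth condition. The second one studies the cohomology of permutational wreath products. The third one contains the counterexamples.

\subsection*{General notations}
If $A$ is a set, then $A^*$ is the free monoid on~$A$ and $\varepsilon$ is its empty word. We write $K^+$ for $KK^*$, where $K$ is a language. Groups are presented as monoids, and they act on sets on the left. For a set~$X$, we denote by $\Zb^{(X)}$ and $\Rb^{(X)}$ the groups of finitely supported maps from~$X$ to~$\Zb$ and to~$\Rb$, and by~$e_x$ the characteristic map of $x\in X$. For a monoid~$M$ and a right $\Zb M$-module~$E$, we write $H^n(M;E)$ for $\mathrm{Ext}^n_{\Zb M}(\Zb,E)$. A field, used as a module, has the trivial action.

\section{A growth condition for convergent presentations}

\subsection{Presentations}

\begin{defi}
A \emph{presentation}, or $2$-polygraph with one $0$-cell, is a pair $\Pc=(A,R)$, where $A$ is a set of letters and $R$ is a set of rules $\ell\to r$, with $\ell$ and $r$ in~$A^*$. A \emph{step} replaces $u\ell v$ by $urv$. The \emph{presented monoid} is the quotient of~$A^*$ by the congruence that the steps generate. The presentation is \emph{convergent} when there is no infinite sequence of steps and each class contains exactly one irreducible word, called its \emph{normal form}. When $A$ and $R$ are finite, the \emph{size} of~$\Pc$ is
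$$
|\Pc| \:=\: |A|+\sum_{(\ell\to r)\in R}|\ell|.
$$
\end{defi}

\begin{defi}
The \emph{Squier complex} of~$\Pc$ has the words as vertices, the steps as edges, and one square for each pair of steps that apply to disjoint factors of the same word. The presentation is \emph{aspherical} when all the components of this complex are simply connected.
\end{defi}

Asphericity says that the empty set is a homotopy basis. A finite aspherical presentation thus has finite derivation type, and it is a polygraphic resolution with no cell above dimension~$2$ \cite{SOK94,GM12}. A group of type~$\Finf$ is finitely presented and of type~$\FP_\infty$, hence it has finite derivation type~\cite{CO96}.

\begin{defi}
Let $A$ be a finite generating set of a monoid~$M$. A \emph{regular cross-section} of~$M$ over~$A$ is a regular language in~$A^*$ that evaluation maps bijectively onto~$M$.
\end{defi}

\begin{lem}\label{L:section}
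A monoid with a regular cross-section over one finite generating set has one over every finite generating set. A monoid with a finite convergent presentation has a regular cross-section.
\end{lem}

\begin{proof}
One replaces each old generator by a word in the new ones with the same value. The image of a regular language under this morphism is regular, and it still contains exactly one word for each element. The irreducible words of a finite presentation are those that avoid finitely many factors, so they form a regular language.
\end{proof}

\subsection{Chains}

\begin{lem}\label{L:letters}
If a monoid has a finite convergent presentation of size~$s$, then it has one of size at most~$s$ whose letters are all irreducible.
\end{lem}

\begin{proof}
One keeps the irreducible letters and the rules whose left-hand side is written with them, and one replaces each right-hand side by its normal form. A new step is a non-empty sequence of old ones, so the new system terminates. Both systems have the same irreducible words. Hence every word in the remaining letters reduces to its old normal form, and to no other irreducible word.
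\end{proof}

\begin{defi}
Let $\Pc$ be a convergent presentation whose letters are irreducible. An \emph{$n$-chain} is a sequence $(w_1,\dots,w_n)$ of non-empty irreducible words such that:
\begin{enumerate}[$\bullet$]
\item the word $w_1$ is a letter;
\item for every $i<n$, the word $w_iw_{i+1}$ is reducible, and all its proper prefixes are irreducible.
\end{enumerate}
The empty sequence is the only $0$-chain.
\end{defi}

\begin{exa}
For the rule $ba\to ab$, the non-empty chains are $(a)$, $(b)$ and $(b,a)$. A finite group of order~$m$ is presented by its multiplication table, with the non-trivial elements as letters. This presentation has $(m-1)^n$ chains of length~$n$.
\end{exa}

\noindent We recall the following theorem:

\begin{thm}[\cite{Anick86,Kobayashi90,Brown92}]\label{T:anick}
Let $M$ be a monoid with a convergent presentation whose letters are irreducible. Then $\Zb$ has a resolution by free right $\Zb M$-modules whose term of degree~$n$ has the $n$-chains as a basis.
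\end{thm}

\subsection{The growth of cohomology}

\begin{prop}\label{P:bound}
Let $M$ be a monoid with a finite convergent presentation of size~$s$. Let $k$ be a field and let $E$ be a right $kM$-module of finite dimension over~$k$. Then, for every $n\geq 1$, one has
$$
\dim_k H^n(M;E) \:\leq\: s^n\dim_k E.
$$
\end{prop}

\begin{proof}
By Lemma~\ref{L:letters}, one may assume that the letters are irreducible. Let $(w_1,\dots,w_n)$ be a chain and let $i<n$. The word $w_iw_{i+1}$ is reducible and its proper prefixes are not, so it ends with the left-hand side~$\ell$ of a rule. Since $w_{i+1}$ is irreducible, it is a non-empty proper suffix of~$\ell$. There are at most $s$ such suffixes, and at most $s$ choices for the letter~$w_1$. Hence there are at most $s^n$ chains of length~$n$. By Theorem~\ref{T:anick}, the space $H^n(M;E)$ is a subquotient of a direct sum of at most $s^n$ copies of~$E$.
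\end{proof}

\begin{rem}
Thus each Betti number $b_n=\dim_kH^n(M;k)$ gives the lower bound $b_n^{1/n}$ on the size of \emph{all} the convergent presentations of~$M$. Squier's condition implies that each of these bounds is finite. Convergence requires that their supremum be finite.
\end{rem}

\section{Permutational wreath products}

\subsection{The associated cube complex}
In this section, we fix a group~$H$ acting on a set~$X$.

\begin{defi}
The group~$H$ acts on $\Zb^{(X)}$ and $\Rb^{(X)}$ by $h\cdot e_x=e_{hx}$. The \emph{wreath product} $W=\Zb\wr_XH$ is the semidirect product $\Zb^{(X)}\rtimes H$. We denote by~$o_n$ the number of orbits of~$H$ on the subsets of~$X$ with $n$ elements. The action is \emph{of finite type} when every~$o_n$ is finite and the pointwise stabilizer of every finite subset of~$X$, including the empty one, is of type~$\Finf$.
\end{defi}

\begin{defi}
We denote by~$Y$ the cube complex on $\Rb^{(X)}$, with the weak topology, whose cubes are the sets $v+[0,1]^S$, for $v\in\Zb^{(X)}$ and $S$ a finite subset of~$X$. The set~$S$ is the \emph{direction} of the cube. The group~$W$ acts on~$Y$ by $(f,h)\cdot y=f+h\cdot y$.
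\end{defi}

\begin{lem}\label{L:cubes}
The complex~$Y$ is contractible. The group~$W$ has $o_n$ orbits of $n$-dimensional cubes. The stabilizer of $[0,1]^S$ is the setwise stabilizer of~$S$ in~$H$.
\end{lem}

\begin{proof}
Every compact subset of~$Y$ lies in a subcomplex $\Rb^S$ with $S$ finite, so all the homotopy groups of~$Y$ vanish. The element $(f,h)$ maps $v+[0,1]^S$ to $f+h\cdot v+[0,1]^{hS}$. A cube determines both its least corner~$v$ and its direction~$S$, and the other two claims follow.
\end{proof}

\subsection{Finiteness}
We use the following standard facts \cite[Sections~7.2 and~7.3]{Geoghegan08}, see also~\cite{Brown87}. A group is of type~$\Finf$ if and only if it is of type~$\mathrm{F}_n$ for every~$n$. Type~$\Finf$ is preserved by finite direct products, and by passing to a subgroup or an overgroup of finite index. Finally, suppose that a group acts on an $(n-1)$-connected simplicial complex, with finitely many orbits of simplices, and that the stabilizer of each simplex fixes it pointwise and is of type~$\mathrm{F}_n$. Then the group is of type~$\mathrm{F}_n$.

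\begin{prop}\label{P:finite}
If the action of~$H$ on~$X$ is of finite type, then $W$ is of type~$\Finf$.
\end{prop}

\begin{proof}
Let us fix $n\geq 1$ and consider the barycentric subdivision of the $n$-skeleton of~$Y$. By Lemma~\ref{L:cubes}, it is $(n-1)$-connected and has finitely many orbits of simplices. A simplex is a flag of cubes of distinct dimensions, so its stabilizer fixes it pointwise. This stabilizer has finite index in that of the largest cube of the flag. The latter is conjugate to the setwise stabilizer in~$H$ of a finite set, which contains the pointwise stabilizer with finite index. Hence all the stabilizers are of type~$\Finf$, and $W$ is of type~$\mathrm{F}_n$.
\end{proof}

\subsection{Orbits and cohomology classes}

\begin{prop}\label{P:classes}
For every~$n$, one has $\dim H^n(W;\Zb/2)\geq o_n$. If $H$ preserves a total order on~$X$, then one also has $\dim H^n(W;\Qb)\geq o_n$.
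\end{prop}

\begin{proof}
Let $k$ be $\Zb/2$ in the first case and $\Qb$ in the second one. In the second case, one orients each cube by listing its direction in increasing order, and $W$ preserves these orientations. In both cases, $W$ permutes the basis of cubes of the cellular chain complex $C_*(Y;k)$.

For an orbit~$O$ of $n$-element subsets, let $c_O$ be the $n$-cochain that takes the value~$1$ on the cubes whose direction is in~$O$, and $0$ on the other ones. It is $W$-invariant. The faces of an $(n+1)$-cube come in opposite pairs, and the two faces of a pair have the same direction and opposite signs. Hence $c_O$ is a cocycle.

Since $Y$ is contractible, $C_*(Y;k)$ is a resolution of~$k$ by $kW$-modules. Let $P_*$ be a free resolution of~$k$ over~$kW$, and let $\varphi:P_*\to C_*(Y;k)$ be a chain map over the identity of~$k$. Then $c_O\circ\varphi$ defines a class~$[c_O]$ in $H^n(W;k)$.

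Let us fix an $n$-element subset~$S$ of~$X$ and restrict this class to the subgroup $\Zb^S$ of~$W$. Both $P_*$ and $C_*(\Rb^S;k)$ are free resolutions of~$k$ over $k\Zb^S$. By the comparison theorem, $\varphi$ is homotopic over $k\Zb^S$ to a homotopy equivalence $P_*\to C_*(\Rb^S;k)$, followed by the inclusion in $C_*(Y;k)$. So the restriction of~$[c_O]$ is the class that $c_O$ defines on the torus $\Rb^S/\Zb^S$. This torus has a single $n$-cell, whose direction is~$S$, and its cellular differential is zero. Thus the restriction is non-zero if and only if $S$ belongs to~$O$. Choosing one set~$S$ in each orbit, one concludes that the classes~$[c_O]$ are linearly independent.
\end{proof}

\section{The converse of Squier's theorem}

\subsection{Lamps on the dyadic square}
Thompson's group~$F$ consists of the increasing piecewise affine homeomorphisms of $[0,1]$ with finitely many breakpoints, all dyadic, and with powers of~$2$ as slopes. It is finitely generated and torsion-free. Any two intervals with dyadic endpoints are related by a piecewise affine homeomorphism of the same kind~\cite{CFP96}. As a consequence, $F$ acts transitively on the $n$-element subsets of~$D$, and the stabilizer of such a subset is isomorphic to~$F^{n+1}$. Moreover, $F$ is of type~$\Finf$ \cite{BG84} and has a regular cross-section~\cite{GS97}.

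\begin{defi}
From now on, $H$ is the group $F\times F$, acting coordinatewise on $X=D\times D$, and $G$ is the wreath product $\Zb\wr_XH$. We equip~$X$ with the lexicographic order, which $H$ preserves. We denote by~$x_0$ the point $(\frac12,\frac12)$ and by~$z$ the element $e_{x_0}$ of~$G$.
\end{defi}

\noindent Since $H$ is transitive on~$X$, the group~$G$ is generated by~$H$ and~$z$.

\begin{lem}\label{L:orbits}
The action of~$H$ on~$X$ is of finite type, and one has $o_n\geq n!$ for every~$n$.
\end{lem}

\begin{proof}
The orbit of an $n$-tuple of points is determined by the two total preorders that its abscissas and its ordinates induce on $\{1,\dots,n\}$. Hence $o_n$ is finite. If the two projections of a finite set have $p$ and $q$ elements, then its pointwise stabilizer is isomorphic to $F^{p+1}\times F^{q+1}$, which is of type~$\Finf$.

Let us fix $d_1<\dots<d_n$ in~$D$. For a permutation~$\sigma$ of $\{1,\dots,n\}$, we consider
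$$
S_\sigma \:=\: \big\{(d_1,d_{\sigma(1)}),\:\dots,\:(d_n,d_{\sigma(n)})\big\}.
$$
The point with the $i$-th smallest abscissa has the $\sigma(i)$-th smallest ordinate, and the action of~$H$ preserves this property. So the sets~$S_\sigma$ lie in distinct orbits.
\end{proof}

\begin{exa}
There are four orbits of pairs of points: horizontal, vertical, increasing and decreasing. By Proposition~\ref{P:classes}, the corresponding commutations of two lamps give four independent classes in $H^2(G;\Qb)$.
\end{exa}

\subsection{The word problem and the normal forms}
We use the following description of the value $(f,h)$ of a word in $z^{\pm1}$ and in generators of~$H$. The element~$h$ is the product of the letters from~$H$. Each occurrence of $z^{\pm1}$ contributes $\pm e_{gx_0}$ to~$f$, where $g$ is the product of the letters from~$H$ that precede it.

\begin{lem}\label{L:ptime}
There is a polynomial-time function on words in the generators of~$G$ that takes the same value on two words if and only if they are equal in~$G$.
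\end{lem}

\begin{proof}
Applying a generator of~$F$, or its inverse, to a dyadic number lengthens its binary expansion by a bounded number of digits. So, for a word of length~$n$, each point $gx_0$ has $O(n)$ digits and is computed in polynomial time. One sorts these points and adds the contributions, to get the ordered list of the non-zero values of~$f$.

Every breakpoint of a product of $n$ generators of~$F$ is the preimage of a breakpoint of one factor under a partial product. This gives $O(n)$ candidates, with $O(n)$ digits each. One evaluates the product on them and discards those where the slope does not change. This yields, in polynomial time, the breakpoints of the two components of~$h$ and their images. The three lists depend only on $(f,h)$, and they determine it.
\end{proof}

\noindent The next proof writes the lamps in increasing order, as is done for ordinary wreath products in~\cite{Bodart22}.

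\begin{lem}\label{L:regular}
The group~$G$ has a regular cross-section.
\end{lem}

\begin{proof}
Let us choose elements $a$, $g_0$, $g_1$ and $m$ of~$F$ such that:
\begin{enumerate}[$\bullet$]
\item one has $a(\frac14)=\frac12$, and $a(x)>x$ for every~$x$ in $(0,1)$;
\item the maps $g_0$ and $g_1$ send $[\frac14,\frac12]$ affinely onto its left half and its right half;
\item one has $m(\frac12)=\frac38$.
\end{enumerate}
We use them, and $a^{-1}$, as letters. Let $J$ be $D\cap(\frac14,\frac12]$. The sets $a^j(J)$, for $j\in\Zb$, form a partition of~$D$. Each point of~$J$ other than~$\frac12$ is the midpoint of exactly one interval obtained from $[\frac14,\frac12]$ by repeated halving. So evaluation at~$\frac12$ is a bijection from the language $K=\{\varepsilon\}\cup\{g_0,g_1\}^*m$ to~$J$. Hence it maps the regular languages
$$
T \:=\: \big(a^*\cup(a^{-1})^+\big)K \qquad\text{and}\qquad C \:=\: a^+K
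$$
bijectively onto~$D$ and onto $D\cap(\frac12,1)$, respectively.

Let us use primes and double primes for the copies of these languages in the two factors of~$H$. Evaluation at~$x_0$ maps $T_2=T'T''$ bijectively onto~$X$, and $C_2=C'T''\cup C''$ bijectively onto the set of points greater than~$x_0$. Let $N$ be a regular cross-section of~$H$, obtained by concatenating cross-sections of its factors, and let $Z$ be $z^+\cup(z^{-1})^+$. We consider the regular language
$$
L \:=\: N \:\cup\: T_2\,Z\,(C_2\,Z)^*\,N.
$$
The words of~$N$ represent, exactly once, the elements $(f,h)$ with $f=0$. Any other word of~$L$ has the form
$$
t\,z^{j_1}\,c_2\,z^{j_2}\cdots c_n\,z^{j_n}\,\nu,
$$
with $t\in T_2$, $c_i\in C_2$, $j_i\neq0$ and $\nu\in N$. Since $H$ preserves the order, the points $x_i=tc_2\cdots c_i\,x_0$ satisfy $x_1<\dots<x_n$. So, if $(f,h)$ is the value of the word, these points are the support of~$f$, and $f(x_i)=j_i$.

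Conversely, let $(f,h)$ be given, with support $x_1<\dots<x_n$ and $n\geq1$. There is exactly one $t\in T_2$ with $tx_0=x_1$. Once $g=tc_2\cdots c_{i-1}$ has been chosen with $gx_0=x_{i-1}$, one has $g^{-1}x_i>x_0$, so there is exactly one $c_i\in C_2$ with $gc_ix_0=x_i$. The exponents are the values of~$f$, and $\nu$ is then determined by~$h$. Hence $(f,h)$ has exactly one representative in~$L$.
\end{proof}

\subsection{A counterexample among groups}

\begin{thm}\label{T:group}
The group $G=\Zb\wr_{D\times D}(F\times F)$ is torsion-free and of type~$\Finf$. Its word problem is decidable in polynomial time, and it has a regular cross-section. It has no finite convergent presentation, over any set of generators.
\end{thm}

\begin{proof}
The group~$G$ is torsion-free because $\Zb^{(X)}$ and~$H$ are. It is of type~$\Finf$ by Lemma~\ref{L:orbits} and Proposition~\ref{P:finite}. The next two claims are Lemmas~\ref{L:ptime} and~\ref{L:regular}.

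Let us assume that $G$ has a finite convergent presentation of size~$s$. Lemma~\ref{L:orbits} and Propositions~\ref{P:classes} and~\ref{P:bound} give, for every $n\geq1$:
$$
n! \:\leq\: o_n \:\leq\: \dim H^n(G;\Qb) \:\leq\: s^n.
$$
Since $n!>(n/3)^n$, this fails for $n=3s$.
\end{proof}

\noindent The obstruction survives the usual ways of enlarging a group.

\begin{cor}\label{C:retract}
None of the following has a finite convergent presentation:
\begin{enumerate}[(1)]
\item a monoid that retracts onto~$G$, such as a direct or free product of~$G$ with any monoid;
\item a group~$\Gamma$ with a subgroup~$\Gamma_0$ of finite index that retracts onto a copy of a subgroup~$G_0$ of finite index of~$G$. In particular, no group commensurable with~$G$ has one.
\end{enumerate}
\end{cor}

\begin{proof}
A retraction of~$M$ onto~$G$ embeds $H^n(G;\Qb)$ in $H^n(M;\Qb)$. In the second case, the transfer, the retraction and Shapiro's lemma give
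$$
H^n(G;\Qb) \:\hookrightarrow\: H^n(G_0;\Qb) \:\hookrightarrow\: H^n(\Gamma_0;\Qb) \:\cong\: H^n\big(\Gamma;\Qb[\Gamma_0\backslash\Gamma]\big).
$$
In both cases, a fixed module of finite dimension has cohomology of dimension at least~$n!$ in every degree~$n$. One concludes by Proposition~\ref{P:bound}.
\end{proof}

\noindent Passing from words to terms does not help either.

\begin{cor}
No finite convergent term rewriting system, over any signature, presents the algebraic theory of $G$-sets.
\end{cor}

\begin{proof}
Let us assume that there is one. In this theory, there is no closed term and each operation depends on a single variable. So, if $f$ is a symbol of arity $n\geq2$, the term $f(y_1,\dots,y_n)$ is equal to a term obtained by replacing one of its variables with a fresh one. These two terms cannot both be irreducible, and each is a renaming of the other. Hence $f(y_1,\dots,y_n)$ is reducible, and $f$ occurs in no normal form.

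One keeps the unary symbols and the rules whose left-hand side is written with them, and one normalizes the right-hand sides. As in Lemma~\ref{L:letters}, this is a finite convergent presentation of the monoid of unary operations, which is~$G$. This contradicts Theorem~\ref{T:group}.
\end{proof}

\begin{rem}
By the main theorem of~\cite{BG09}, the function of Lemma~\ref{L:ptime} is computed by a convergent polygraphic program with a polynomial interpretation. So rewriting can decide equality in~$G$ efficiently, provided that it may pass through expressions that do not denote elements of~$G$.
\end{rem}

\begin{exa}
The exponential bound can fail by a much larger margin. Thompson's group~$V$, which is of type~$\Finf$ \cite{Brown87}, acts on the set~$X'$ of clopen subsets of the Cantor set. Any two non-empty clopen sets are related by a bijection made of finitely many prefix replacements. So the orbit of an $n$-tuple is determined by which of its $2^n$ Boolean atoms are non-empty, and its stabilizer is a finite power of~$V$. Thus the action is of finite type, and $\Zb\wr_{X'}V$ is of type~$\Finf$.

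To make the $n$ sets distinct, it suffices that the $n$ atoms contained in exactly one of them be non-empty. The other atoms can be chosen empty or not at will. By Proposition~\ref{P:classes}, one gets
$$
\dim H^n(\Zb\wr_{X'}V;\Zb/2) \:\geq\: 2^{2^n-n}/n!\,.
$$
\end{exa}

\subsection{An aspherical counterexample among monoids}
We now give a monoid whose resolution stops in dimension~$2$. It comes from a machine that rounds the length of its tape down to a power of~$2$, over and over again.

\begin{defi}
The alphabet of the presentation~$\Pc_0$ is the disjoint union of
$$
A_l=\{\lb,0,1\}, \qquad A_r=\{\rb,\bar0,\bar1,c\}, \qquad Q=\{p_0,p_1,p_2,p_3,\tau,\beta,\rho\}.
$$
The elements of~$Q$ are called \emph{states}, and $0$, $1$, $\bar0$, $\bar1$ are called \emph{digits}. The rules are the following ones, where $i$ ranges over $\{0,1,2,3\}$ and $q$ over $\{\tau,\beta,\rho\}$:
$$
\begin{array}{llll}
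p_i\,\bar0\to0\,p_i, & \lb\,q\to\lb\,p_0, & & \\[1mm]
p_0\,\bar1\to0\,p_1, \quad& p_1\,\bar1\to1\,p_2, \quad& p_2\,\bar1\to0\,p_3, \quad& p_3\,\bar1\to1\,p_2, \\[1mm]
p_0\,\rb\to\rho\,\rb\,c, \quad& p_1\,\rb\to\rho\,\rb\,c, \quad& p_2\,\rb\to\tau\,\rb, & p_3\,\rb\to\tau\,\rb, \\[1mm]
0\,\tau\to\tau, & 1\,\tau\to\beta\,\bar1, & 0\,\beta\to\beta\,\bar0, & 1\,\beta\to\beta\,\bar1, \\[1mm]
0\,\rho\to\rho\,\bar1, & 1\,\rho\to\rho\,\bar1. & &
\end{array}
$$
We denote by~$M_0$ the presented monoid. A \emph{block} is a word of $A_l^*\,Q\,A_r^*$.
\end{defi}

Intuitively, the states~$p_i$ move to the right and turn every other~$1$ into~$0$. If they have met at least two digits~$1$, then $\tau$ erases the trailing zeros and $\beta$ moves back. Otherwise, the machine emits a letter~$c$, and $\rho$ resets all the digits to~$1$.

\begin{lem}\label{L:aspherical}
The presentation~$\Pc_0$ is aspherical. Two blocks are equal in~$M_0$ if and only if they have a common reduct.
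\end{lem}

\begin{proof}
At most one step applies to a given block. Let us check that no non-empty sequence of steps leads from a block to itself. No rule erases~$c$, so such a cycle does not use the two rules that create it. If all its states are among the~$p_i$, then each step shortens the word on the right of the state, which is impossible. If none of them is, then each step shortens the word on the left, which is impossible too.

So the cycle enters~$p_0$, and it later leaves $p_2$ or $p_3$ for~$\tau$. In between, it uses the rule $p_0\bar1\to0p_1$, which decreases the number of digits $1$ and~$\bar1$. Only $0\rho\to\rho\bar1$ increases this number. But $\rho$ does not occur in the cycle, since it can only be entered by creating a~$c$. This is a contradiction.

Hence the graph of steps between blocks has out-degree at most~$1$ and no directed cycle. In a graph of out-degree at most~$1$, every cycle is directed, and two vertices are connected if and only if their forward orbits meet. So this graph is a forest, and the second claim holds.

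Now, let $w$ be any word. To each occurrence of a state, one attaches the maximal run of letters of~$A_l$ before it and the maximal run of letters of~$A_r$ after it. This gives a factorization
$$
w \:=\: u_0B_1u_1\cdots B_ku_k,
$$
where the~$B_i$ are blocks and the~$u_i$ contain no state. Both sides of every rule are blocks. So a step, taken forward or backward, modifies a single~$B_i$ and preserves the rest of the factorization. Two steps on~$w$ are disjoint exactly when they lie in different blocks. Therefore the component of~$w$ in the Squier complex is the $2$-skeleton of a product of $k$ trees, and it is simply connected.
\end{proof}

\begin{defi}
We consider the regular set of blocks
$$
\Sc \:=\: \lb\,\{0,1\}^*\,Q\,\{\bar0,\bar1\}^*\,\rb\,c^*.
$$
The \emph{tape} of a word of~$\Sc$ is its sequence of digits, with the bars removed. We denote by~$W_n$ the word $\lb\,p_0\,\bar1^n\,\rb$, and by~$\Pi$ the set made of~$0$ and of the powers of~$2$.
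\end{defi}

\begin{lem}\label{L:rounding}
A word of~$\Sc$ with $m$ digits reduces, in $O(m^2+1)$ steps, to a word $W_pc^j$ with $p\in\Pi$ and $p\leq m$. For every $p\in\Pi$, the word~$W_p$ reduces to $W_pc$, through words whose tapes all have length~$p$.
\end{lem}

\begin{proof}
A step always applies to a word of~$\Sc$. It stays in~$\Sc$ and does not lengthen the tape. After at most one round trip, the state is~$p_0$ at the left end. From there, a round trip either resets the tape or decreases its number of digits~$1$. So, after $O(m^2+1)$ steps, one reaches a word $W_nc^j$ with $n\leq m$.

The word~$W_0$ reduces to $W_0c$. For $n\geq1$, the tape of~$W_n$ is $(0^{2^i-1}1)^k$ with $i=0$ and $k=n$. When $k\geq2$, one round trip turns such a tape into
$$
\big(0^{2^{i+1}-1}1\big)^{\lfloor k/2\rfloor},
$$
and it erases digits only when $k$ is odd. When $k=1$, the round trip is a reset. Hence $W_n$ reduces to $W_pc$, where $p$ is the largest power of~$2$ such that $p\leq n$. If $n$ is a power of~$2$, then no digit is erased on the way.
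\end{proof}

\begin{thm}\label{T:monoid}
The monoid~$M_0$ has a finite aspherical presentation, and its word problem is decidable in polynomial time. It has no finite convergent presentation, over any set of generators.
\end{thm}

\begin{proof}
The first claim is Lemma~\ref{L:aspherical}. By its proof, two words are equal in~$M_0$ if and only if their factorizations have the same factors~$u_i$ and their corresponding blocks are equal in~$M_0$. So it suffices to compare blocks.

Let us call a block \emph{closed} when it has the form $uwv$, with $w\in\Sc$ and $v$ not starting with~$c$. In a block that is not closed, the state changes direction at most once, so the block reaches an irreducible word in linearly many steps. A closed block reduces forever, and $u$ and $v$ are never modified. By Lemma~\ref{L:rounding}, there is a $p\in\Pi$ such that it reduces to $uW_pc^jv$ for all large~$j$. This number is the eventual length of the tape of~$w$, and it is computed in polynomial time. By Lemma~\ref{L:aspherical}, the class of a closed block contains only closed blocks, and the triple $(u,p,v)$ characterizes it. The class of any other block is characterized by its irreducible reduct. This solves the word problem in polynomial time.

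In particular, $\Sc$ is a union of classes, namely those of the words~$W_p$ for $p\in\Pi$, and these classes are pairwise distinct. So $\Sc$ contains infinitely many classes. By Lemma~\ref{L:rounding}, at most $2+\log_2N$ of them contain a word of length at most~$N$.

Let us assume that $M_0$ has a finite convergent presentation. By Lemma~\ref{L:section}, it has a regular cross-section~$L$ over the alphabet of~$\Pc_0$. The language $L\cap\Sc$ is regular and infinite. Hence it contains all the words $xy^jx'$, $j\in\Nb$, for some words $x$, $x'$ and some non-empty word~$y$. These words lie in distinct classes, and the number of those of length at most~$N$ grows linearly with~$N$. This contradicts the logarithmic bound.
\end{proof}

\section*{Future directions}

\subsection*{Groups of finite dimension}
The group~$G$ has infinite cohomological dimension. This is forced by our method, since Proposition~\ref{P:bound} gives no obstruction for a group with a finite classifying space. We do not know whether such a group, when its word problem is decidable, always has a finite convergent presentation. The method says nothing about~$F$ itself, whose Betti numbers are bounded~\cite{BG84}. It would answer Otto's question on automatic groups~\cite{RTA91} negatively if one could find an automatic group whose Betti numbers grow faster than every exponential.

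\subsection*{Embeddings}
Corollary~\ref{C:retract} excludes the overmonoids that retract onto~$G$, but the growth of cohomology is not inherited by arbitrary submonoids. We thus leave open the question, which goes back to G\"unther Bauer~\cite{Bauer85}, whether every finitely generated monoid with a decidable word problem embeds in one with a finite convergent presentation. It has recently been announced that every finitely generated group with a decidable word problem embeds in a simple group of type~$\Finf$ \cite{OpenAI26}. Theorem~\ref{T:group} shows that the properties of such an overgroup recorded by Squier's conditions cannot, by themselves, produce a convergent presentation.

\subsection*{Higher polygraphs}
A finite convergent $3$-polygraph can have infinitely many critical branchings, and it need not have finite derivation type~\cite{GM09}. So Proposition~\ref{P:bound} does not carry over as it stands. For the polygraphs with finitely many critical branchings, one can ask how fast the number of their higher analogues may grow. Any such bound would give a quantitative obstruction of the kind used here.

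\end{document}
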